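\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\an}{\mathrm{an}}
\newcommand{\res}{\mathbf 1_{\mathrm{res}}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ff}{\mathfrak f}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Failure of enhanced dissipation near the 2D Couette flow\\ in every Sobolev space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Small Gevrey perturbations of the periodic 2D Couette flow lose their streamwise dependence in a time of order $\mathbf{Re}^{1/3}$. We prove that no such enhancement holds at finite regularity. In every $H^N$ neighborhood of the Couette flow there are solutions of the unforced Navier--Stokes equations whose streamwise dependent velocity has a size independent of $\mathbf{Re}$ at a time of order $\mathbf{Re}$, the bare viscous time. For Baire generic $H^N$ data, chosen independently of the viscosity, there is no quantitative enhancement at all. In the construction, a chain of echoes leaves behind a shear flow which is stable at the wavelength of the data and unstable at longer wavelengths. In particular, arbitrarily small smooth perturbations of the Couette flow can converge, under the Euler equations, to a linearly unstable shear flow.

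{\small\tableofcontents}

\section{Introduction}

The vorticity $\omega$ and velocity $U=(U^x,U^y)$ of a perturbation of the Couette flow $(y,0)$ on $\T\times\R$ solve
\begin{equation}\label{NS}
\partial_t\omega+y\partial_x\omega+U\cdot\nabla\omega=\nu\Delta\omega,\qquad U=\nabla^\perp\Delta^{-1}\omega,
\end{equation}
where $\nabla^\perp=(-\partial_y,\partial_x)$ and $\nu=\mathbf{Re}^{-1}$. Let $P_0$ be the average in $x$ and $P_{\neq}=I-P_0$. Kelvin's solution of the linearized equation shows that $P_{\neq}\omega$ decays like $e^{-c\nu t^3}$, much faster than under the heat equation. This is \emph{enhanced dissipation}.

Bedrossian, Masmoudi and Vicol \cite{BMV}, building on the inviscid theory of \cite{BM}, proved that the effect survives the nonlinearity for data whose size does not depend on $\nu$. For data of small size $\epsilon$ in a Gevrey class $\mathcal G^{\lambda;s}$ with $s>1/2$, they obtain
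\begin{equation}\label{BMV}
\norm{P_{\neq}\omega(t)}_2+\langle t\rangle^2\norm{U^y(t)}_2\lesssim\epsilon\langle\nu t^3\rangle^{-m}
\end{equation}
for any prescribed $m$. See \cite{LMZ1} for the case $s=1/2$ and \cite{BHIW} for a channel. In Sobolev spaces, enhanced dissipation is known when the data shrink with the viscosity: for size $\nu^{1/2}$ by \cite{BVW}, and for size $\nu^{1/3}$ by \cite{MZ,WZ}. This leaves a basic question. Does the $x$-dependence of a small smooth perturbation always disappear in a time $o(\mathbf{Re})$, or is Gevrey regularity needed for the phenomenon itself?

The negative results that we know of are of two kinds. The first concerns rough data. There are unstable shear flows \cite{Gill,LL} and non-shear steady states \cite{LZ} close to the Couette flow in weak norms; see \cite{LMZ2} for the viscous problem. In these examples the dangerous structure is already in the data, and the vorticity is large in $H^N$ for large $N$. The second kind concerns smooth data and rests on echoes. Deng and Masmoudi \cite{DM} proved that the Euler profile can grow by a large factor when $s<1/2$, and Deng and Zillinger \cite{DZ} analyzed echo chains in a linearized model. For plasmas see \cite{Bed} and the recent works \cite{Luo,ZZ}. Such growth is compatible with fast relaxation, since viscosity removes the waves which carry the echoes at time $\mathbf{Re}^{1/3}$.

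We show that the echoes can leave a trace which viscosity does not remove until time $\mathbf{Re}$, and that this trace destroys enhanced dissipation.

\subsection{Statement of Theorem}

Let $\cX^N$ be the space of vorticities with $\norm{\omega}_{\cX^N}=\norm{\omega}_{H^N}+\norm{U}_2<\infty$.

\begin{theorem}\label{main}
For every integer $N\ge1$ and every $\epsilon>0$ there are a Schwartz function $\omega_{in}$ with $\norm{\omega_{in}}_{\cX^N}\le\epsilon$ and a constant $c>0$ with the following properties.
\begin{itemize}
\item[(i)] The velocity of the Euler solution with datum $\omega_{in}$ converges in $L^2$, as $t\to\infty$, to a smooth shear $(U_\infty(y),0)$. The Euler equations on $\T\times\R$, linearized at $(y+U_\infty(y),0)$, have an eigenvalue with positive real part.
\item[(ii)] For every $\nu\in(0,c)$ and every time $T$ with $\nu^{-1/2}\le T\le c\nu^{-1}$, there is a smooth datum $\omega_{in}^{\nu,T}$ with
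\[
\norm{\omega_{in}^{\nu,T}-\omega_{in}}_{\cX^N}\le e^{-cT}
\]
for which the solution of \eqref{NS} satisfies
\begin{equation}\label{lower}
\norm{P_{\neq}\omega(T)}_2\ge\norm{U^y(T)}_2\ge c .
\end{equation}
\end{itemize}
\end{theorem}

The dependence of the data on $\nu$ can be removed at an arbitrarily small cost.

\begin{corollary}\label{generic}
Let $N\ge1$, and let $\varrho(\nu)\ge\nu^{1/2}$ be any function tending to $0$ as $\nu\to0$. For every datum in a residual subset of $\cX^N$ there is a sequence $\nu_j\to0$ such that the solutions of \eqref{NS} with this datum and viscosity $\nu_j$ satisfy
\[
\norm{U^y(T_j)}_2>\varrho(\nu_j)\qquad\text{at}\qquad T_j=\varrho(\nu_j)\,\nu_j^{-1}.
\]
\end{corollary}

\begin{remark}
By Theorem \ref{main}, on no ball of $\cX^N$ around the origin does $P_{\neq}\omega$ decay uniformly on a time scale $o(\nu^{-1})$. Nor does $U^y$ decay at any rate which is uniform in $\nu$. Thus both parts of \eqref{BMV} fail in every $C^\infty$ neighborhood of the Couette flow. The scale $\nu^{-1}$ is the natural upper limit, since Nash's inequality makes any vorticity in $L^1\cap L^2$ decay like $\langle\nu t\rangle^{-1/4}$.
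\end{remark}

\begin{remark}
The lower bound \eqref{lower} holds at the prescribed time $T$; we do not claim it on the whole interval $[0,T]$. The constant $c$ depends on $N$ and $\epsilon$. Our data are not small in any Gevrey class, and we leave open whether Theorem \ref{main} holds in $\mathcal G^{\lambda;s}$ for $s<1/2$. The proof of Corollary \ref{generic} uses that the domain is unbounded.
\end{remark}

The proof is laid out in \S\ref{sec:proof}. It has three main ideas.
\begin{itemize}
\item We take $\omega_{in}$ to be $2\pi/L$-periodic in $x$, with $L$ large. A finite chain of echoes turns a tiny seed into an oscillating shear whose vorticity gradient is much larger than $1$ and much smaller than $L$. This shear is a small perturbation within the class of $2\pi/L$-periodic flows, but it is unstable to longer waves. Its length scale does not depend on $\nu$, so it lasts for a time of order $\nu^{-1}$.
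\item The periodic solution must be controlled for all time, uniformly in $\nu$, although it lies far outside the scope of \eqref{BMV}. We do this in analytic $L^1$-Fourier norms with a weight in the $x$-frequency that matches the gain of one echo. The coordinates are those of \cite{BMV}, and our resonance weights are simplified versions of those in \cite{BM}. The use of analytic norms with a shrinking radius is close in spirit to \cite{GNR}.
\item A long-wave perturbation of the initial data must survive the period in which the short waves are still present. Their gradient grows like $t$, so they are not perturbative in $L^2$. We treat this period in the same analytic norms. A cone argument of the type used for nonlinear instability (compare \cite{BGS}) then follows the growth up to time $T$.
\end{itemize}

\subsection{Notation and conventions}

We write $a(z,v)=\sum_k\int\hat a_k(\eta)e^{ikz+i\eta v}d\eta$, so that products correspond to convolutions. The $L^1$ norm in $(k,\eta)$ is $\norm{\cdot}_1$. For a weight $A(t,k,\eta)$ we put $\norm a_A=\norm{A\hat a}_1$, and for a further multiplier $\mu$ we put $\norm{\mu a}_A=\norm{\mu A\hat a}_1$. Nonnegative functions of $(k,\eta)$ are treated as Fourier transforms in these norms.

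The construction has one large parameter $\Lambda$. Implicit constants never depend on $\nu$ or $t$. They may depend on $N$ and on the function $\chi$ below, and they depend on $\Lambda$ only where we write $\lesssim_\Lambda$ or say so.

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{The initial data}

Let $\Lambda$ be a large integer and set
\begin{equation}\label{par}
\theta=\Lambda^{-16},\qquad L=\Lambda^{17},\qquad t_0=\Lambda^{32},\qquad H=\Lambda^{64N},\qquad K=82N^2 .
\end{equation}
Fix an even function $\chi$ with $0\le\hat\chi\in C_c^\infty(-1,1)$ and $\chi(0)=1$. Define
\[
f_{in}(z,v)=\frac{2\Lambda}{H}\chi(v)\cos z+\frac{2\theta}{\Lambda^KH}\chi(v)\cos(Kz+Hv).
\]
We call the first term the \emph{pump} and the second the \emph{seed}. Let $\bar\omega$, with velocity $\bar U$, solve \eqref{NS} for $t\ge t_0$ with $\bar\omega(t_0,x,y)=f_{in}(x-t_0y,y)$. The datum of Theorem \ref{main} is
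\[
\omega_{in}(x,y)=\bar\omega(t_0,Lx,Ly),\qquad\norm{\omega_{in}}_{\cX^N}\lesssim\Lambda^{1-15N}+\Lambda^{81N^2-K}.
\]
Its norm is at most $\epsilon$ for large $\Lambda$.

If $\omega$ solves \eqref{NS}, then $\omega(t_0+t,Lx,Ly)$ solves \eqref{NS} with viscosity $\nu/L^2$. From now on we therefore start at time $t_0$ and work on the long cylinder $(\R/2\pi L\Z)\times\R$. The solution $\bar\omega$ is $2\pi$-periodic in $x$, while its perturbations may have wavenumbers in $L^{-1}\Z$.

\subsection{Coordinate transform}

We use the coordinates of \cite[\S2.2]{BMV}. Let $\bar U_0=P_0\bar U^x$ and define
\[
(\partial_t-\nu\partial_y^2)\Phi=\bar U_0,\quad\Phi(t_0)=0,\qquad v=y+\Phi/t,\qquad z=x-tv .
\]
Let $f$, $\phi$, $h$, $G$ denote $\bar\omega$, $\Delta^{-1}P_{\neq}\bar\omega$, $\partial_yv-1$, $\bar U_0-\Phi/t$, regarded as functions of $(t,z,v)$. Put $v'=1+h$, $g=G/t$, $f_0=P_0f$, $q=f_0+h$, and
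\[
\partial^L=\partial_v-t\partial_z,\qquad\Delta_L=\partial_z^2+(\partial^L)^2,\qquad
\mathcal T=\partial_t+g\partial_v-\nu\big(\partial_z^2+(v')^2(\partial^L)^2\big).
\]
We have $\partial_tv=g+\nu\partial_y^2v$ and $(\partial_t-\nu\partial_y^2)\bar U_0=P_0(\bar U^y\bar\omega)$. The chain rule then gives, with $\nabla=\nabla_{z,v}$,
\begin{subequations}\label{sys}
\begin{align}
\mathcal Tf&=-v'\nabla^\perp\phi\cdot\nabla f, &&\partial_z^2\phi+v'\partial^L(v'\partial^L\phi)=P_{\neq}f,\label{sysf}\\
\mathcal Th&=-q/t, &&\mathcal Tq+q/t=-v'P_0(\nabla^\perp\phi\cdot\nabla f),\label{sysh}\\
\mathcal TG+G/t&=Q, &&Q=P_0(f\partial_z\phi).\label{sysG}
\end{align}
\end{subequations}
At time $t_0$ we have $f=f_{in}$ and $h=q=G=0$.

Throughout we write
\[
\tau=t/H,\qquad\zeta=\eta/H,\qquad D=1+|k|+|\zeta|,\qquad p=k^2+(\eta-kt)^2 .
\]
A frequency is \emph{resonant} if $k\ne0$ and $|\eta-kt|\le t/4$. The indicator of this set, and the corresponding multiplier, is $\res$.

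Let $f^P$ solve $\partial_tf^P=\nu\Delta_Lf^P$ with the pump as datum. It is never resonant. Put $f^1=f-f^P$. The echoes are produced by the operator
\[
\cL a=\partial_v(\res\Delta_L^{-1}a)\,\partial_zf^P .
\]
We let $f^E$ solve $\partial_tf^E=\nu\Delta_Lf^E+\cL f^E$ with the seed as datum.

\subsection{The main estimates}

Let $R=R_0\Lambda$, where $R_0$ is an absolute constant fixed in Lemma \ref{lem:echo}. Set $\norm a_{\an}=\norm{R^{|k|}e^{2D}\hat a}_1$. The first step, proved in \S\ref{sec:global}, says that $f$ stays close to $f^P+f^E$ forever.

\begin{proposition}[Global bounds]\label{prop:global}
If $\Lambda$ is large, then for all $\nu\in(0,1]$ the coordinates are globally defined, and for all $t\ge t_0$,
\begin{gather}
\norm{f}_{\an}\lesssim\frac{\Lambda^2}H,\qquad\norm{f^1}_{\an}+\int_{t_0}^\infty\norm\phi_{\an}\,dt\lesssim\frac{\Lambda^4\theta}H,\qquad\norm{f^1-f^E}_{\an}\lesssim\frac{\theta}{\Lambda H},\label{g1}\\
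\big\lVert\sup_te^{2D}|\hat h|\big\rVert_1\lesssim H^{-1},\qquad\norm G_{\an}+\int_{t_0}^\infty\big(\norm g_{\an}+\norm Q_{\an}\big)dt\lesssim H^{-2},\label{g2}\\
\norm\phi_{\an}\lesssim\Lambda^2H^{-1}\big(t^{-2}+e^{-\tau/2}\big).\label{g3}
\end{gather}
\end{proposition}

Let $C_2$ be the absolute constant in Lemma \ref{lem:w}, and let $\beta=2\pi^K\theta/(K!)^2$. Define
\begin{equation}\label{alpha}
\alpha=\text{an element of }L^{-1}\Z\text{ nearest to }\tfrac\pi2\beta e^{-(C_2+4)},\qquad\kappa=(C_2+2)\alpha/H .
\end{equation}
Since $L^{-1}=\theta/\Lambda$, we have $\alpha\approx\theta$.

Let $\cH$ be the space of vorticities $w$ on the long cylinder with $\norm w_\cH^2=\norm w_2^2+\norm{P_0U^x[w]}_2^2<\infty$, where $U[w]$ is the velocity of $w$. This norm is equivalent to $\norm{U[w]}_{H^1}$. The second step is proved in \S\ref{sec:shear}.

\begin{proposition}[The limiting shear]\label{prop:shear}
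If $\Lambda$ is large, there is $U_\infty\in H^\infty(\R)$ with the following properties. Put $u_\infty=y+U_\infty$ and $\Omega_\infty=-U_\infty'$.
\begin{itemize}
\item[(a)] For each $m$ and $\nu t\le1$, we have $\norm f_{H^m}+t^2\norm\phi_{H^m}+\norm{\langle y\rangle\bar\omega}_{L^1}\lesssim_{\Lambda,m}1$.
\item[(b)] If $t\to\infty$ and $\nu t\to0$, then $\bar U_0\to U_\infty$ in every $H^m$ and $v-u_\infty\to0$ in $C^1$. For $\nu=0$, $\bar U(t)\to(U_\infty,0)$ in $L^2$.
\item[(c)] If $\nu$ is small and $\frac12\nu^{-2/5}\le t\le\nu^{-1}$, then $\norm{\nabla P_{\neq}\bar\omega}_{L^2\cap L^\infty}\lesssim_\Lambda t^{-1/4}$.
\item[(d)] The operator $\mathcal Aw=-u_\infty\partial_xw-\Omega_\infty'U^y[w]$ on $\cH$ has an eigenfunction of wavenumber $\alpha$ whose eigenvalue has real part $\mu_*>\kappa$.
\end{itemize}
\end{proposition}

This already proves Theorem \ref{main}(i). In the rest of this section $\Lambda$ is fixed and all constants may depend on it. By (a), in the original variables and for $\nu t\le1$,
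\begin{equation}\label{lab}
\norm{\nabla\bar U}_\infty+t\norm{P_{\neq}\bar U}_{L^2\cap L^\infty}+t^2\norm{\bar U^y}_{L^2\cap L^\infty}+t^{-1}\norm{\nabla\bar\omega}_{L^2\cap L^\infty}\lesssim1 .
\end{equation}

The operator $\mathcal A$ is the sum of a skew-adjoint operator and a compact one. So $S(t)=e^{t\mathcal A}$ is a compact perturbation of a unitary group. Outside the closed unit disc, the spectrum of $S(1)$ consists of isolated eigenvalues of finite multiplicity. Let $\Pi$ be the Riesz projection for those of modulus at least $e^{\mu_*}$. It has finite rank, commutes with translations in $x$, and vanishes on functions of $y$ alone.

Consider intervals $I_j=[a_j,b_j]$ with $b_j-a_j\to\infty$, functions $w_j:I_j\to\cH$, and positive functions $E_j$ on $I_j$. We call $(w_j,E_j)$ \emph{asymptotically linear} if there is $C$ such that the following two conditions hold.
\begin{itemize}
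\item $\norm{w_j}_\cH\le CE_j$, and $E_j(t)\le Ce^{C(t-s)}E_j(s)$ for $s\le t$.
\item Suppose that along a subsequence $s_j,s_j+\sigma_j\in I_j$, $\sigma_j\to t\ge0$ with $\sigma_j\ge0$, and $w_j(s_j)/E_j(s_j)\rightharpoonup a$. Then $w_j(s_j+\sigma_j)/E_j(s_j)\rightharpoonup S(t)a$, and
\begin{equation}\label{AL}
\limsup\frac{E_j(s_j+\sigma_j)}{E_j(s_j)}\le Ce^{\kappa t}+C\int_0^te^{\kappa(t-s)}\norm{S(s)a}_\cH\,ds .
\end{equation}
\end{itemize}
The next lemma is proved in the Appendix.

\begin{lemma}[Cone lemma]\label{lem:cone}
Let $(w_j,E_j)$ be asymptotically linear, with $E_j(a_j)\lesssim\norm{\Pi w_j(a_j)}_\cH$. Then for large $j$ and all $s\in I_j$,
\[
E_j(b_j)\lesssim\norm{\Pi w_j(b_j)}_\cH,\qquad E_j(s)\lesssim e^{-\kappa(b_j-s)}E_j(b_j).
\]
\end{lemma}

The third step, proved in \S\ref{sec:bloch}, carries a perturbation past the lifetime of the pump.

\begin{proposition}[A growing perturbation]\label{prop:grow}
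Let $\nu_j\to0$ and $t_j=\nu_j^{-2/5}$. For large $j$, the equation \eqref{NS} with viscosity $\nu_j$, linearized at $\bar\omega$, has a smooth real solution $w_j$ with
\[
\norm{w_j(t_0)}_{\cX^N}\le\nu_j^{-1},\qquad1+\norm{w_j(t_j)}_\cH\lesssim\norm{\Pi w_j(t_j)}_\cH .
\]
\end{proposition}

\subsection{Conclusion of the proof}

Suppose that Theorem \ref{main}(ii) fails for every $c>0$. After rescaling, there are sequences
\[
\nu_j\to0,\qquad c_j\to0,\qquad T_j\ge\nu_j^{-1/2},\qquad\nu_jT_j\to0,
\]
such that every smooth perturbation of $\bar\omega(t_0)$ of norm at most $e^{-\kappa T_j/3}$ gives $\norm{U^y(T_j)}_2\le c_j$. For $0<\delta\le e^{-\kappa T_j/2}$, let $\bar\omega+w^\delta$ be the solution with datum $\bar\omega(t_0)+\delta w_j(t_0)$. For large $j$ these data are among the ones just described.

\emph{Up to time $t_j$.} Consider the linearized momentum equation with a force $F$. By \eqref{lab}, its solution $U[w]$ obeys
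\[
\tfrac{d}{dt}\norm{U[w]}_2\lesssim\norm{U[w]}_2+\norm F_2,\qquad
\tfrac d{dt}\norm w_2^2+\nu\norm{\nabla w}_2^2\lesssim t\norm{U[w]}_2\norm w_2+\nu^{-1}\norm F_2^2 .
\]
On $[t_0,t_j]$ the solution operator from $H^1\times L^2_tL^2$ to $L^\infty_tH^1\cap L^2_tH^2$ therefore has norm at most $e^{Ct_j}$. The map $U\mapsto U\cdot\nabla U$ is bounded and quadratic from the latter space to $L^2_tL^2$. Since $T_j/t_j\to\infty$, the contraction principle gives
\[
\norm{w^\delta(t_j)-\delta w_j(t_j)}_\cH\le\delta^2e^{Ct_j}=o(\delta).
\]
Hence
\begin{equation}\label{start}
\delta+\norm{w^\delta(t_j)}_\cH\lesssim\norm{\Pi w^\delta(t_j)}_\cH .
\end{equation}

\emph{From $t_j$ to $T_j$.} Put $\epsilon_j=(c_j+T_j^{-2})^{1/2}$ and $M_j(\delta)=\sup_{[t_j,T_j]}\norm{w^\delta}_\cH$. Suppose that $M_j(\delta_j)\le\epsilon_j$ along a subsequence. We claim that $w=w^{\delta_j}$ and $E=\norm w_\cH$ are asymptotically linear on $[t_j,T_j]$. We have
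\begin{align*}
\partial_tw+\big((y,0)+\bar U+U[w]\big)\cdot\nabla w-\nu\Delta w&=-U[w]\cdot\nabla\bar\omega,\\
(\partial_t-\nu\partial_y^2)P_0U^x[w]&=P_0\big(U^y[w](w+P_{\neq}\bar\omega)+\bar U^yw\big).
\end{align*}
By Proposition \ref{prop:shear}, $\nabla(\bar\omega-\Omega_\infty)$ and $\bar U-(U_\infty,0)$ tend to zero uniformly on this interval. Also $\norm{U^y[w]}_{L^\infty_yL^2_x}\lesssim\norm w_2$. Energy estimates therefore give
\[
E'\le\norm{\Omega_\infty'U^y[w]}_2+o(1)E .
\]
Testing the equation shows that the normalized solutions are weakly equicontinuous in time, and that every weak limit solves $\partial_tw=\mathcal Aw$. The map $w\mapsto\Omega_\infty'U^y[w]$ is compact, so \eqref{AL} follows. This proves the claim.

Lemma \ref{lem:cone} and \eqref{start} now give
\begin{equation}\label{end}
\delta_je^{\kappa(T_j-t_j)}+M_j(\delta_j)\lesssim\norm{w(T_j)}_\cH\lesssim\norm{\Pi w(T_j)}_\cH .
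\end{equation}
This is impossible for $\delta_j=e^{-\kappa T_j/2}$. So $M_j(e^{-\kappa T_j/2})>\epsilon_j$ for all large $j$. The function $M_j$ is continuous and tends to $0$ with $\delta$, so we can choose $\delta_j$ with $M_j(\delta_j)=\epsilon_j$.

The operator $\Pi$ is compact and vanishes on the kernel of $w\mapsto U^y[w]$. Hence for every $e>0$ we have $\norm{\Pi w}_\cH\le e\norm w_\cH+C_e\norm{U^y[w]}_2$. Together with \eqref{end} and \eqref{lab}, this yields
\[
\epsilon_j\lesssim\norm{U^y[w(T_j)]}_2\lesssim c_j+T_j^{-2}=\epsilon_j^2,
\]
a contradiction. The first inequality in \eqref{lower} is immediate from the Biot--Savart law. Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{generic}]
Let $\mathcal O_n$ be the set of data with $\norm{U^y(\varrho(\nu)/\nu)}_2>\varrho(\nu)$ for some $\nu<1/n$. It is open, and by Baire's theorem it suffices to show that it is dense.

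Let $a\in\cX^N$ and $\epsilon>0$. Theorem \ref{main} gives $\nu<1/n$ and a datum $b$ of norm at most $2\epsilon$ which satisfies this strict inequality. Consider the datum $a+b(x,y-Y)$. The map $\omega\mapsto\omega(t,x+Yt,y+Y)$ preserves \eqref{NS} and turns this datum into $a(x,y+Y)+b$, which converges weakly to $b$ as $Y\to\infty$. The corresponding velocities are bounded in $H^1$ on bounded time intervals. By local compactness and uniqueness, they converge weakly at each time to the solution with datum $b$. Lower semicontinuity of the norm shows that $a+b(x,y-Y)\in\mathcal O_n$ for large $Y$.
\end{proof}

\section{Properties of the norms}\label{sec:norms}

All implicit constants in this section are absolute.

\subsection{The weights}

Set $m_0=1$ and
\begin{gather*}
m_k=1+\frac{\tau}{1+|\zeta-k\tau|}\ \ (k\neq0),\qquad m_*=\max_km_k,\qquad\rho=\min_{l\ne0}|\zeta-l\tau|,\\
r=\frac{1+|\zeta|}{(1+\tau)(1+\rho)},\qquad\mu_k=D+|k|m_k+(1+|\zeta|)\max_{l\ne k}m_l .
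\end{gather*}
The factor $m_k$ gives extra regularity to a mode near its critical time, and $\mu_k$ is the weight that the stream function must carry.

Fix $\vartheta\in C_c^\infty(-\frac12,\frac12)$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $[-\frac14,\frac14]$. With $\ell(d)=\operatorname{sgn}(d)\log(1+|d|)$, define
\[
\log W(\tau,\zeta)=3\min(1,\tau)\sum_{l\ge1}\ell(|\zeta|-l\tau)\,\vartheta\Big(\frac{|\zeta|-l\tau}\tau\Big).
\]
At most one term of the sum is nonzero. The weight $W$ drops at each critical time and recovers slowly in between.

\begin{lemma}\label{lem:w}
There are absolute constants $C_0,C_1,C_2$ such that the following hold.
\begin{itemize}
\item[(i)] Replacing $\zeta$ by $\zeta'$ changes $W$ by a factor at most $C(1+|\zeta-\zeta'|)^{C_0}$, and changes $m_k,m_*,r,\mu_k$ by a factor at most $C(1+|\zeta-\zeta'|)^2$. Moreover $W(\tau,0)=1$, $|\partial_\zeta\log W|\le C_2-2$, and
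\begin{equation}\label{km}
m_*\le2(1+|\zeta|),\qquad|k|m_k\le3|k|+|\zeta|m_k .
\end{equation}
\item[(ii)] For $m=m_k$ or $m=m_*$, we have $\partial_\tau\log(Wm)\le-r+C_1D(1+\tau)^{-3/2}$.
\item[(iii)] If $\Gamma\ge t_0t^{-2}D+r/H$, then
\begin{gather}
t^{-2}\big(Dm_k+(1+|\zeta|)m_*\big)\lesssim\Gamma/t_0,\qquad m_*/t\lesssim1/t+\Gamma,\label{K1}\\
\mu_k/p\lesssim m_k\big(\Gamma/t_0+\res\,k^2/p\big)\qquad(k\ne0).\label{K2}
\end{gather}
At resonant frequencies $\mu_k\approx|k|(1+\tau)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The claims about $m_k,m_*,r,\mu_k$ follow from the triangle inequality. For the second part of \eqref{km}, note that $m_k>3$ forces $\tau>2$ and $|\zeta-k\tau|<\tau/2$, so that $|k|\le|\zeta|$.

We have $|\log W|\le3\log(1+\tau)$, which settles the claim about $W$ when $|\zeta-\zeta'|\ge\tau$. When $|\zeta-\zeta'|<\tau$, at most two terms of the sum matter. For these we use $|\ell(d)-\ell(d')|\le2\log(1+|d-d'|)$, and $\tau^{-1}|d-d'|\log(1+\tau)\le\log(1+|d-d'|)$ for $|d-d'|\le\tau$. The bound on $\partial_\zeta\log W$ follows by differentiation.

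(ii) With $d=\zeta-k\tau$ and $k\neq0$, we have $\partial_\tau m_k=(1+\zeta\operatorname{sgn}d)/(1+|d|)^2$. Hence $|\partial_\tau\log m|\le r$. The active index $l$ in $W$ satisfies $l\tau\le2|\zeta|$. For $\tau\le1$ this gives $|\partial_\tau\log W|+r\lesssim D$. For $\tau\ge1$ it gives
\[
-\partial_\tau\log W\ge\frac{3l}{1+\rho}\mathbf 1_{\rho\le\tau/4}-CD\tau^{-2}\log(1+\tau).
\]
If $\rho\le\tau/4$, then $r\le\frac54l/(1+\rho)$. Otherwise $r\lesssim D\tau^{-2}$. This proves (ii).

(iii) We have $(1+|\zeta|)m_*\lesssim D+\mathbf 1_{\tau\ge1}\tau^2r$, and $\tau^2r/t^2=r/H^2$. With \eqref{km}, this gives the first part of \eqref{K1}. Next, $m_*/t=1/t+H^{-1}(1+\rho)^{-1}$. The last term is $\lesssim1/t$ if $\rho>\tau/4$, and $\lesssim r/H$ otherwise.

At nonresonant frequencies $p\ge t^2/16$, so \eqref{K2} follows from \eqref{K1}. At resonant frequencies $m_l\lesssim1$ for $l\ne k$. Hence $\mu_k\approx|k|(1+\tau)\le|k|m_k(1+\rho)$, and $p=k^2+H^2\rho^2$. If $\rho\le1$, then $\mu_k\lesssim k^2m_k$. If $\rho>1$, then $\tau>4$ and $|k|(1+\rho)/p\lesssim r/H^2$.
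\end{proof}

\subsection{Norms and products}

Let $\gamma(t)\ge t_0t^{-2}$ be a function on $[t_0,T]$ with $\int\gamma\,dt\le2$. Define
\begin{equation}\label{lam}
\lambda(t_0)=2C_1+5,\qquad\dot\lambda=-\gamma-C_1H^{-1}(1+\tau)^{-3/2},
\end{equation}
so that $\lambda\ge3$. With $\sigma=2C_0+10$, put
\[
B=R^{|k|}e^{\lambda D}D^\sigma W,\qquad A=m_kB,\qquad A^*=m_*B|_{k=0},\qquad\Gamma=\gamma D+r/H .
\]
By Lemma \ref{lem:w}(ii), $\partial_tA\le-\Gamma A$ and $\partial_tA^*\le-\Gamma A^*$. The space-time norms are
\[
\norm a_Y=\big\lVert\sup_{t\le T}A|\hat a|\big\rVert_1+\int_{t_0}^T\norm{\Gamma a}_A\,dt,\qquad
\norm a_X=\norm a_Y+\nu\int_{t_0}^T\norm{pa}_A\,dt .
\]
For functions of $v$ alone, $Y^*$ and $X^*$ are defined in the same way with $A^*$.

Suppose that $\partial_ta-\nu\Delta_La+\iota a/t=F$ with $\iota\in\{0,1\}$. Integrating the inequality for $\partial_t(A|\hat a|)$ at each frequency gives
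\begin{equation}\label{basic}
\norm a_X+\iota\int\norm a_A\frac{dt}t\le2\norm{a(t_0)}_A+2\int\norm F_A\,dt,
\end{equation}
and likewise for the starred norms. Since $\int_\R k^2p^{-1}dt=\pi$, \eqref{K2} gives
\begin{equation}\label{Z}
\int\norm{\mu\res\Delta_L^{-1}a}_B\,dt\lesssim\norm a_Y,\qqu\int\norm{\mu(1-\res)\Delta_L^{-1}P_{\neq}a}_B\,dt\lesssim t_0^{-1}\norm a_Y .
\end{equation}

\begin{lemma}[Products]\label{lem:prod}
Let $b$ depend only on $v$. Then $A|\widehat{ba}|\lesssim(A^*|\hat b|)*(A|\hat a|)$ and $\norm{ba}_Y\lesssim\norm b_{Y^*}\norm a_Y$. The same holds with stars throughout if $a$ also depends only on $v$. The norm $\norm\cdot_B$ is submultiplicative up to a constant. Furthermore,
\begin{align}
\norm{\nabla^\perp\psi\cdot\nabla a}_A&\lesssim H\norm{\mu\psi}_B\norm a_B+H\norm\psi_B\min\big\{(1+\tau)\norm{Da}_B,\ t^2t_0^{-1}\norm{\Gamma a}_B\big\},\label{P2}\\
\norm{\mu(b\psi)}_B&\lesssim\norm b_B\norm{\mu\psi}_B+\norm{Db}_{A^*}\norm\psi_B,\label{P3}\\
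\norm{P_0(a\partial_z\psi)}_{A^*}&\lesssim\norm{\mu\psi}_B\norm a_B+\norm\psi_B\norm{Da}_B .\label{P4}
\end{align}
For $a=f^P$ the last term of \eqref{P2} can be omitted. The resulting bound holds for each of the two terms in $\nabla^\perp\psi\cdot\nabla f^P$, and it holds for $\partial_z\psi\,\partial_vf^P$ without the factor $H$.
\end{lemma}

\begin{proof}
Write $(k,\eta)=(l,\xi)+(j,\xi')$ and $D'=D(j,\xi')$. If $D'\lesssim D(l,\xi)$, we call $(l,\xi)$ the high frequency. In that case Lemma \ref{lem:w}(i) and the subadditivity of $D$ give
\[
B(k,\eta)\lesssim B(l,\xi)B(j,\xi')D'^{-10}.
\]
Using the spare powers of $D'$, we may evaluate any of $m_k,m_*,\mu_k$ at $\xi$ in place of $\eta$, and $\Gamma$ at $(l,\xi)$ in place of $(k,\eta)$. Together with $m_k\le m_*$, this proves the first assertions. It also proves \eqref{P3}, because $\mu_k\lesssim Dm_*$.

Consider \eqref{P2} when $\psi$ has the high frequency. The symbol is at most $|l\xi'|+|j\xi|$. If $j=0$, then $m_k(\xi)|l\xi'|\le HD'\mu_l(\xi)$. If $j\ne0$, then $k\ne l$. Using $|l|\le|k|+|j|$ and \eqref{km}, we get
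\[
m_k(\xi)\big(|l\xi'|+|j\xi|\big)\lesssim|\xi'|D'\mu_l(\xi)+HD'\mu_l(\xi).
\]
This gives the first term of \eqref{P2}. On the spectrum of $f^P$ we have $D'\le3$ and $|\xi'|\le1$, so only this case is needed for $a=f^P$. When $a$ has the high frequency, we bound the symbol by $HDD'$ and use either $m_k\le1+\tau$ or \eqref{K1}.

In \eqref{P4} the two $z$-frequencies are opposite, so $\partial_z$ can be put on the low factor. We then use $m_*\le\mu_l$ or $m_*\le2D$.
\end{proof}

\subsection{The echo operator}

On its own, $\cL$ is large: each echo gains a factor of order $\Lambda$. The weight $R^{|k|}$ pays for this gain.

\begin{lemma}\label{lem:echo}
There is an absolute constant $R_0$ such that, for large $\Lambda$, every solution of $\partial_ta-\nu\Delta_La=\cL a+F$ obeys
\[
\norm a_X\lesssim\Lambda^3\Big(\norm{a(t_0)}_A+\int\norm F_A\,dt\Big).
\]
\end{lemma}

\begin{proof}
Let $n=\Lambda^3$ if $k\ne0$ and $\operatorname{sgn}(k)(\eta-kt)\ge-t/4$, and let $n=1$ otherwise. This weight is nonincreasing in time. So \eqref{basic} and \eqref{Z} remain true when all weights are multiplied by $n$. Call the resulting norm $\norm\cdot_{X,n}$.

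The operator $\cL$ sends a resonant frequency $(l,\xi)$, where $n=\Lambda^3$, to $(l\pm1,\eta)$ with $|\eta-\xi|\le1$. The size of its symbol is at most $(\Lambda/H)|\xi|/p\le\Lambda\mu_l/p$. At the output frequency $m_k\lesssim1$. If $|k|=|l|-1$, we gain $R^{-1}$. If $|k|=|l|+1$, we lose $R$, but the output has passed its critical time and $n=1$ there. Therefore
\[
\int\norm{n\cL a}_A\,dt\lesssim\Lambda\big(R^{-1}+R\Lambda^{-3}\big)\int\norm{n\mu\res\Delta_L^{-1}a}_B\,dt\lesssim\Big(\frac1{R_0}+\frac{R_0}\Lambda\Big)\norm a_{X,n}.
\]
This is absorbed by choosing first $R_0$ and then $\Lambda$ large.
\end{proof}

\section{Elliptic estimate}

Put $\tilde h=(1+h)^{-1}-1$ and $e=|\hat h|+|\widehat{\tilde h}|$. Let $\fh=2\sum_{n\ge1}e^{*n}$, the sum of the convolution powers of $e$. If $h$ is small in one of the algebra norms above, then $\fh$ is bounded in that norm by a constant times the norm of $h$.

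\begin{lemma}\label{lem:ell}
Let $h$ be small, and let $\phi$ solve the elliptic equation in \eqref{sysf}. Put $\ff=|\widehat{P_{\neq}f}|+\fh*|\widehat{P_{\neq}f}|$. Then, with convolutions in $\eta$,
\begin{align}
p^{1/2}|\hat\phi|&\le p^{-1/2}\ff+\fh*(p^{-1/2}\ff),\label{E1}\\
\big|\hat\phi+p^{-1}\widehat{P_{\neq}f}\big|&\le p^{-1}\big(\fh*|\widehat{P_{\neq}f}|\big)+\fh*(p^{-1}\ff).\label{E2}
\end{align}
\end{lemma}

\begin{proof}
Divide the equation by $v'$. With $F=(1+\tilde h)P_{\neq}f$, it becomes
\[
\Delta_L\phi=F-\partial^L(h\partial^L\phi)-\tilde h\partial_z^2\phi .
\]
Hence $p^{1/2}|\hat\phi+p^{-1}\hat F|\le e*(p^{1/2}|\hat\phi|)$. Iteration gives
\[
p^{1/2}|\hat\phi+p^{-1}\hat F|\le\tfrac12\fh*(p^{-1/2}|\hat F|),
\]
which implies \eqref{E1}. For \eqref{E2}, use $p(\eta)^{-1/2}p(\xi)^{-1/2}\le p(\eta)^{-1}+p(\xi)^{-1}$ and the identity $e+\frac12\fh+\frac12\fh*e=\fh$.
\end{proof}

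\section{Global estimate: proof of Proposition \ref{prop:global}}\label{sec:global}

We make the estimates on the Galerkin system, in which the evolution equations of \eqref{sys} are truncated to $|k|+|\eta|\le n$, with $n$ large. There all norms are finite and continuous in time. The truncation only decreases moduli of Fourier transforms, so the estimates are uniform in $n$. For fixed $\nu>0$, the system is uniformly parabolic on bounded time intervals while $\frac12\le v'\le2$, and the Galerkin solutions converge in $H^m$ to the smooth solution. The bounds \eqref{g1}--\eqref{g3} pass to the limit by Fatou's lemma. They keep $v'$ close to $1$, so the coordinates never degenerate.

We let the loss of radius depend on the solution:
\[
\gamma=t_0t^{-2}+\theta^{-1/2}H\big(Z+\norm g_{A^*}\big),\qquad Z(t)=\norm{\mu p^{-1}\ff}_B .
\]
Then \eqref{lam} is an ordinary differential equation for $\lambda$. Assume on $[t_0,T]$ the bootstrap hypotheses
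\begin{equation}\label{boot}
\norm{f^1}_X\le\Lambda^4\theta/H,\qquad\norm h_{Y^*}\le1/H,\qquad\int\gamma\,dt\le2 .
\end{equation}
They hold for a short time, because the seed has $A$-norm $\lesssim R^K\Lambda^{-K}\theta/H\lesssim\theta/H$. We shall improve all three. We use freely that $t_0^{-1}=\theta^2$ and $H^{-1}\le\theta^4$.

\subsection{The stream function}

On the spectrum of $f^P$ we have $A\lesssim\Lambda$ and $r\lesssim(1+\tau)^{-2}$. Therefore
\[
\norm{f^P}_X+\norm f_X\lesssim\Lambda^2/H,\qquad\big\lVert\fh*|\widehat{P_{\neq}f}|\big\rVert_Y\lesssim\Lambda^2/H^2 .
\]
Since $f^P$ is nonresonant, \eqref{Z} gives
\begin{equation}\label{Zint}
\int Z\,dt\lesssim\frac{\Lambda^4\theta}H+\frac{\Lambda^2}{t_0H}+\frac{\Lambda^2}{H^2}\lesssim\frac{\Lambda^4\theta}H .
\end{equation}
Recall that $\mu\gtrsim1+\tau$ at resonant frequencies and $p\gtrsim t^2$ elsewhere. By \eqref{E2},
\begin{equation}\label{philow}
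\norm\phi_B\lesssim\norm{p^{-1}\ff}_B\lesssim\frac{\Lambda^2}{Ht^2}+\frac Z{1+\tau}\lesssim\frac{\theta^{1/2}\gamma}H .
\end{equation}
Let $\phi^R=\res\Delta_L^{-1}f^1$. Combining \eqref{E2}, \eqref{Z}, \eqref{P3} and \eqref{philow}, we find
\begin{equation}\label{phihigh}
\int\norm{\mu(\phi-\phi^R)}_B\,dt\lesssim\frac{\Lambda^2}{t_0H}+\frac{\Lambda^2}{H^2}+\frac1H\int Z\,dt+\frac{\norm\fh_{Y^*}}H\lesssim\frac{\Lambda^2\theta^2}H .
\end{equation}
Also $\int(\norm{\mu\phi^R}_B+\norm{\mu\phi}_B)\,dt\lesssim\Lambda^4\theta/H$.

\subsection{The nonlinearity}

Put $\mathcal N=\nabla^\perp\phi\cdot\nabla f$. Then
\[
\mathcal N+\cL f^1=\nabla^\perp\phi\cdot\nabla f^1+\nabla^\perp(\phi-\phi^R)\cdot\nabla f^P+\partial_z\phi^R\,\partial_vf^P .
\]
We apply \eqref{P2} to each term. For the first term, we insert the middle bound of \eqref{philow}. We pair its $t^{-2}$ part with the second entry of the minimum and its $Z$ part with the first entry. This gives
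\[
\int\norm{\nabla^\perp\phi\cdot\nabla f^1}_A\,dt\lesssim H\Big(\frac{\Lambda^4\theta}H\Big)^2+\Big(\frac{\Lambda^2}{t_0}+\theta^{1/2}\Big)\norm{f^1}_Y .
\]
The other two terms contribute $\Lambda^4\theta^2/H$ and $\Lambda^6\theta/H^2$. In the same way, $\int\norm{\cL f^1}_A\,dt\lesssim\Lambda^6\theta/H$. Altogether,
\begin{equation}\label{NL}
\int\norm{\mathcal N+\cL f^1}_A\,dt\lesssim\frac{\Lambda^4\theta^{3/2}}H,\qquad\int\norm{\mathcal N}_A\,dt\lesssim\frac{\Lambda^6\theta}H .
\end{equation}
Similarly, \eqref{P4} and \eqref{philow} give $\int\norm Q_{A^*}dt\lesssim(\Lambda^6\theta+\Lambda^2\theta^{1/2})H^{-2}\lesssim H^{-2}$.

\subsection{The coordinate system}

By Lemma \ref{lem:prod} and the choice of $\gamma$, for any $a$,
\begin{equation}\label{pert}
\int\norm{g\partial_va}_A\,dt\lesssim\theta^{1/2}\norm a_Y,\qquad
\nu\int\big\lVert((v')^2-1)(\partial^L)^2a\big\rVert_A\,dt\lesssim H^{-1}\norm a_X,
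\end{equation}
and the same holds with stars. So \eqref{basic} remains valid, with a larger constant, when $\partial_t-\nu\Delta_L$ is replaced by $\mathcal T$. Applied to \eqref{sysG} and to the equation for $q$, it gives
\[
\norm G_{Y^*}+\int\norm g_{A^*}dt\lesssim H^{-2},\qquad\norm q_Y+\int\norm q_A\frac{dt}t\lesssim\frac{\Lambda^6\theta}H .
\]
By the second part of \eqref{K1}, the last bound controls $\int\norm{q/t}_{A^*}dt$. Hence $\norm h_{Y^*}\lesssim\Lambda^6\theta/H$. By \eqref{Zint}, $\int\gamma\,dt\le1+C\Lambda^4\theta^{1/2}$. This improves the last two hypotheses in \eqref{boot}.

\subsection{The vorticity}

The difference $f^1-f^E$ vanishes at $t_0$ and solves
\[
(\partial_t-\nu\Delta_L-\cL)(f^1-f^E)=-(\mathcal N+\cL f^1)-h\mathcal N-g\partial_vf+\nu((v')^2-1)(\partial^L)^2f .
\]
We have $\int\norm{g\partial_vf^P}_A\,dt\lesssim\Lambda^2/H^2$. With \eqref{NL} and \eqref{pert}, this bounds the time integral of the $A$-norm of the right side by $C\Lambda^4\theta^{3/2}/H$. Lemma \ref{lem:echo} now yields
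\[
\norm{f^1-f^E}_X\lesssim\frac{\Lambda^7\theta^{3/2}}H=\frac\theta{\Lambda H},\qquad\norm{f^E}_X\lesssim\frac{\Lambda^3\theta}H .
\]
This improves the first hypothesis in \eqref{boot}, so all the estimates hold for $T=\infty$.

Since $B\gtrsim R^{|k|}e^{3D}$, we obtain \eqref{g1} and \eqref{g2}. Finally, \eqref{g3} follows from \eqref{E2}, because $D\ge3\tau/4$ at resonant frequencies. \qed

\section{The limiting shear: proof of Proposition \ref{prop:shear}}\label{sec:shear}

\subsection{Convergence and decay}

In this subsection constants may depend on $\Lambda$.

The $L^1$ norm of $\bar\omega$ does not increase, so $\hat f$ is bounded. Together with \eqref{g1}, this bounds $f$ in every $H^m$. For $k\ne0$ we have $p^{-1}\lesssim\langle\eta\rangle^2t^{-2}$, so \eqref{E2} and Young's inequality give $\norm\phi_{H^m}\lesssim t^{-2}$. Also
\[
\tfrac d{dt}\norm{\langle y\rangle\bar\omega}_{L^1}\lesssim\big(\norm{\bar U^y}_\infty+\nu\big)\norm{\bar\omega}_{L^1}.
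\]
This proves (a).

By (a), $\norm Q_{L^2\cap L^\infty}\lesssim t^{-2}$. The equation for $\bar U_0$ then gives
\[
\norm{\bar U_0(t)-\bar U_0(s)}_2\lesssim s^{-1}+\nu(t-s)\qquad(s\le t).
\]
On bounded time intervals, $\bar U$ converges to the Euler solution as $\nu\to0$, by the classical energy estimate. The Euler solution inherits these bounds, so its mean velocity has a limit $U_\infty$. The last display and interpolation give the convergence of $\bar U_0$ claimed in (b). In the original variables $(\partial_t-\nu\partial_y^2)(tG)=tQ$, so $\norm G_\infty\lesssim t^{-1}\log t$. Since $v=y+\bar U_0-G$, the rest of (b) follows by interpolation and \eqref{lab}.

For (c), put $Y(t)=\norm{P_{\neq}\bar\omega}_2$. We have $p\gtrsim t^2$ for $k\ne0$ and $|\eta|\le t/2$. Thus (a) gives $\norm{\nabla P_{\neq}\bar\omega}_2^2\ge ct^2Y^2-Ct^{-8}$. The enstrophy balance for the nonzero modes gives
\[
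(Y^2)'\le-2\nu\norm{\nabla P_{\neq}\bar\omega}_2^2+Ct^{-2}Y\le-c\nu t^2Y^2+C\nu^{-1}t^{-6}.
\]
For $t\ge\frac12\nu^{-2/5}$, it follows that $Y^2\lesssim e^{-c\nu t^3}+\nu^{-2}t^{-8}\lesssim t^{-3}$. Interpolating with (a), we get $\norm{P_{\neq}f}_{H^3}\lesssim t^{-5/4}$. Returning to the original variables costs one power of $t$ in the gradient, and this proves (c).

\subsection{The echo chain}

Constants are again independent of $\Lambda$. Consider the part of $f^E$ with $\eta>0$; the other part is its complex conjugate. Let $\nu\to0$ with $t$ fixed, so that viscosity may be ignored.

As long as the spectrum lies in $|\eta-H|\le K+2$, the mode $l$ can be resonant only during
\[
J_l=\{t:\ |H-lt|\le t/4+K+2\}.
\]
For large $H$, the intervals $J_{K+1},J_K,\dots,J_1$ are disjoint, occur in this order, and lie in $[t_0,2H]$. During $J_l$ the mode $l$ does not change. It feeds the mode $l+1$, which is never resonant again, and the mode $l-1$, which was zero until then. Each step widens the spectrum by at most $1$, so the assumption on the spectrum persists. The feeding of the mode $l-1$ is given by
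\[
\partial_t\hat f^E_{l-1}=-\frac\Lambda H\,\hat\chi*\big(\res\,\eta\,p^{-1}\hat f^E_l\big).
\]
Since $\int\res\,p^{-1}dt=\pi l^{-2}+O(H^{-1})$, this step multiplies the profile by $-\pi\Lambda l^{-2}\chi(v)$, up to a relative error $O(H^{-1})$ in $L^1_\eta$. The number $K$ of steps is even. Hence for fixed $t\ge2H$,
\[
\partial_vP_0f^E=-\beta\chi^{K+1}(v)\sin(Hv)+O(\theta/H)+o_{\nu\to0}(1),
\]
uniformly in $v$.

By \eqref{g1}, replacing $f^E$ by $f$ adds an error $O(\theta/\Lambda)$. By \eqref{g2}, $|\bar U_0|+|v-y|\lesssim H^{-2}$ and $|v'-1|\lesssim H^{-1}$. Letting $\nu\to0$ and then $t\to\infty$, we obtain
\begin{equation}\label{profile}
u_\infty''(y)=\beta\chi^{K+1}(y)\sin(Hy)+O(\theta/\Lambda),\qquad u_\infty(y)=y+O(H^{-2}),
\end{equation}
uniformly in $y$. Profiles of this type are classical examples of instability \cite{Gill,LL}. We check directly that the error terms do no harm.

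\subsection{Instability}

Put $s_*=C_2+4$. We look for a phase speed $c=s/H$ with $|s-\pi-is_*|\le\frac12$. Rayleigh's equation is $\psi''-\alpha^2\psi=V\psi$ with $V=u_\infty''/(u_\infty-c)$. It is equivalent to $\psi=\mathsf T\psi$ on $L^\infty(\R)$, where
\[
\mathsf T\psi(y)=-\frac1{2\alpha}\int e^{-\alpha|y-y'|}V(y')\psi(y')\,dy' .
\]
Let $V^0=\beta\chi^{K+1}(y)\sin(Hy)/(y-c)$. Define the functional $\mathsf l(\psi)=-\frac1{2\alpha}\int V^0\psi\,dy$ and the rank one operator $\mathsf T^0\psi=\mathsf l(\psi)e^{-\alpha|y|}$.

By \eqref{profile}, $|V-V^0|\lesssim\theta\Lambda^{-1}|y-c|^{-1}$. We also have $|e^{-\alpha|y-y'|}-e^{-\alpha|y|}|\le\alpha|y'|$ and $\alpha\approx\theta$. Therefore
\[
\norm{\mathsf T-\mathsf T^0}\lesssim\Lambda^{-1}\log H,\qquad\norm{\mathsf l}\lesssim\log H,
\]
where $\log H=64N\log\Lambda$. The nonzero function $\psi=(I-\mathsf T+\mathsf T^0)^{-1}e^{-\alpha|y|}$ solves $\psi=\mathsf T\psi$ exactly when $\mathsf l(\psi)=1$. As $\Lambda\to\infty$, uniformly in $s$,
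\[
\mathsf l(\psi)=-\frac\beta{2\alpha}\int\chi^{K+1}(Y/H)\frac{\sin Y}{Y-s}\,dY+o(1)=-e^{s_*}e^{is}+o(1).
\]
Here we integrated by parts to pass to the limit, and used $\int\frac{\sin Y}{Y-s}dY=\pi e^{is}$ and \eqref{alpha}.

The function $\mathsf l(\psi)$ is holomorphic in $s$. By Rouch\'e's theorem it equals $1$ at some $s=\pi+is_*+o(1)$. Then $e^{i\alpha x}V\psi\in\cH$ is an eigenfunction of $\mathcal A$ with eigenvalue $-i\alpha c$. Its real part is $(s_*+o(1))\alpha/H>\kappa$. This proves (d). \qed

\section{Long waves: proof of Proposition \ref{prop:grow}}\label{sec:bloch}

In the coordinates $(z,v)$, the linearized equation is
\begin{equation}\label{lin}
\mathcal Tw+v'\nabla^\perp\phi\cdot\nabla w+v'\nabla^\perp\psi\cdot\nabla f=0,\qquad\partial_z^2\psi+v'\partial^L(v'\partial^L\psi)=w .
\end{equation}
We consider complex solutions with wavenumbers in $\alpha+\Z$. In this section we write them as
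\[
w=e^{i\alpha(z+tv)}\sum_k\int\hat w_k(t,\eta)e^{ikz+i\eta v}d\eta,\qquad\text{where }z+tv=x .
\]
The operators $\partial_z$, $\partial_v$, $\partial^L$ act on $\hat w$ as $i(k+\alpha)$, $i(\eta+\alpha t)$, $i(\eta-kt)$, and $\partial_t$ acts as $\partial_t-\alpha\partial_\eta$. Accordingly we now set $p=(k+\alpha)^2+(\eta-kt)^2$, which for $k\ne0$ is comparable to the old $p$. Lemma \ref{lem:ell} holds with this $p$ and with all modes of $w$ in place of $P_{\neq}f$. The a priori estimates below are again justified by Galerkin truncation.

\subsection{The short waves do not take over}

Let $T_1$ be large depending on $\Lambda$, and let $t\ge T_1$. Put $\tilde m_k=m_k$ for $k\ne0$ and $\tilde m_0=1+\tau/(1+|\zeta|)$. Define
\begin{gather*}
\tilde\gamma=t_0t^{-2}+t_0H\norm g_{\an},\qquad\tilde\lambda(T_1)=1,\qquad\tilde\lambda'=-\tilde\gamma-C_1H^{-1}(1+\tau)^{-3/2},\\
\tilde B=R^{|k|}e^{\tilde\lambda D}W,\qquad\tilde A=\tilde m_k\tilde B,\qquad\tilde\Gamma=\tilde\gamma D+r/H+\alpha/H .
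\end{gather*}
By \eqref{g2}, $\frac12\le\tilde\lambda\le1$. Let $\psi^\flat$ be the part of $\Delta_L^{-1}w$ with $k=0$ and $|\eta|\le H$, and put $\mathcal F=v'\nabla^\perp\psi^\flat\cdot\nabla f$. The next lemma says that any growth faster than $e^{\kappa t}$ must be driven by $\psi^\flat$.

\begin{lemma}\label{lem:bloch}
For $T_1\le s\le t$,
\[
\norm{w(t)}_{\tilde A}\lesssim\Lambda^3e^{\kappa(t-s)}\norm{w(s)}_{\tilde A}+\Lambda^3\int_s^te^{\kappa(t-s')}\norm{\mathcal F(s')}_{\tilde A}\,ds' .
\]
\end{lemma}

\begin{proof}
We have $|\partial_\zeta\log\tilde A|\le C_2$ and $\partial_t\log\tilde m_0\le1/t\le\alpha/H$. By Lemma \ref{lem:w}(ii) and \eqref{alpha},
\[
(\partial_t-\alpha\partial_\eta)\log(e^{-\kappa t}\tilde A)\le-\tilde\Gamma .
\]
Define norms $\tilde Y,\tilde X$ on $[s,t]$ as in \S\ref{sec:norms}, using $e^{-\kappa t}\tilde A$ and $\tilde\Gamma$, and taking the supremum in time along the lines $\eta+\alpha t=\mathrm{const}$. Then \eqref{basic} holds in these norms. In the rest of the proof, time integrals include the factor $e^{-\kappa t}$.

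The background is bounded in a norm of radius $2$, while $\tilde\lambda\le1$. So it may always be treated as the low factor in the proof of Lemma \ref{lem:prod}. The symbol of the bracket between a frequency $(l,\xi)$ of $w$ or $\psi$ and a frequency $(j,\xi')$ of the background is $(l+\alpha)\xi'-j(\xi+\alpha t)$. Hence the role of $\mu_l$ is played by
\[
\tilde\mu_l=D+(1+|l|)\tilde m_l+(1+|\zeta|+\tau)\max_{k\ne l}\tilde m_k .
\]
That is, $\norm{\nabla^\perp a\cdot\nabla b}_{\tilde A}\lesssim H\norm{\tilde\mu a}_{\tilde B}\norm b_{\an}$ for a background function $b$.

We need three bounds on $\tilde\mu$. First, at every frequency $\tilde\mu_l\lesssim Dm_l+(1+|\zeta|)m_*+(1+|l|)\tilde m_l+\tau^2$. Since $H^{-2}\lesssim\alpha/(Ht_0)$, \eqref{K1} gives
\begin{equation}\label{B1}
t^{-2}\tilde\mu_l\lesssim\tilde\Gamma/t_0 .
\end{equation}
Second, at resonant frequencies $\tilde\mu_l\approx|l|(1+\tau)$, so \eqref{K2} holds for $\tilde\mu$. Third, considering $|\zeta|\le\tau/2$ and $|\zeta|>\tau/2$ separately, we find $\tilde\mu_0\lesssim\tilde m_0(1+|\zeta|)^2$. Consequently $\tilde\mu_0/p\lesssim\tilde m_0\tilde\Gamma/t_0$ for $|\eta|\ge H$. For $|\eta|\le H$ we have $\tilde\mu_0/p\lesssim\tilde m_0/p$, and the time integral of $1/p$ along each line is at most $\pi\alpha^{-2}$.

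Let $\psi^R=\res\Delta_L^{-1}w$. These bounds, \eqref{E2} and \eqref{g2} give
\[
\int\norm{\tilde\mu\psi^R}_{\tilde B}\lesssim\norm w_{\tilde Y},\qquad
\int\norm{\tilde\mu(\psi-\psi^R-\psi^\flat)}_{\tilde B}\lesssim\Big(\frac1{t_0}+\frac1{\alpha^2H}\Big)\norm w_{\tilde Y}\lesssim\theta^2\norm w_{\tilde Y}.
\]
Write \eqref{lin} as
\[
\partial_tw-\nu\Delta_Lw=\partial_v\psi^R\,\partial_zf^P-\mathcal F+\mathcal E .
\]
The time integral of the $\tilde A$-norm of each term of $\mathcal E$ is bounded by $C\norm w_{\tilde X}$ times the following factor:
\begin{itemize}
\item $t_0^{-1}$ for $g\partial_vw$, whose norm is $\lesssim H\norm g_{\an}\norm{Dw}_{\tilde A}+\alpha\norm G_{\an}\norm w_{\tilde A}$;
\item $H^{-1}$ for $\nu((v')^2-1)(\partial^L)^2w$;
\item $\Lambda^2/t_0$ for $v'\nabla^\perp\phi\cdot\nabla w$, by \eqref{B1} and because \eqref{g3} gives $H\norm\phi_{\an}\lesssim\Lambda^2t^{-2}$ for $t\ge T_1$;
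\item $\Lambda^4\theta$ for $v'\nabla^\perp(\psi-\psi^\flat)\cdot\nabla f^1$;
\item $\Lambda^2\theta^2$ for $v'\nabla^\perp(\psi-\psi^R-\psi^\flat)\cdot\nabla f^P$;
\item $\Lambda^2/H$ for $\partial_z\psi^R\,\partial_vf^P$ and for $h\nabla^\perp\psi^R\cdot\nabla f^P$.
\end{itemize}
All these factors are $o(\Lambda^{-3})$.

The proof of Lemma \ref{lem:echo} applies to the remaining term $\partial_v\psi^R\,\partial_zf^P$, provided the absolute constant $R_0$ was chosen large enough. Indeed, the weight $n$ is nonincreasing along the lines, $|\xi+\alpha t|\le H\tilde\mu_l$, and $\tilde m_k\lesssim1$ at the output frequencies, including $k=0$. We can therefore absorb $\mathcal E$, and the lemma follows.
\end{proof}

\subsection{Asymptotic linearity}

From now on $\Lambda$ is fixed and constants may depend on it. Let $P_\alpha$ be the projection on the wavenumber $\alpha$, which is the mode $k=0$. Set
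\[
E^{\an}=t^{-1}\norm w_{\tilde A},\qquad E=E^{\an}+\norm{P_\alpha w}_2 .
\]
For $k\ne0$ we have $p^{-1/2}\lesssim D/t$. For $k=0$ we have $p^{-1/2}\lesssim1\lesssim D\tilde m_0/t$. So Lemma \ref{lem:ell} gives
\begin{equation}\label{vel}
\norm{U[w]}_\infty+t^{-2}\norm{\nabla_{z,v}w}_\infty+\norm{\nabla_{z,v}(I-P_\alpha)\psi}_\infty\lesssim E^{\an}.
\end{equation}

\begin{lemma}\label{lem:AL}
Let $\nu_j\to0$ and $t_j=\nu_j^{-2/5}$. Let $a_j\to\infty$ with $t_j-a_j\to\infty$. Let $w_j$ be nonzero solutions of \eqref{lin} with $E_j(a_j)<\infty$, where the weights are defined with $T_1=a_j$. Then $(P_\alpha w_j,E_j)$ is asymptotically linear on $[a_j,t_j]$.
\end{lemma}

\begin{proof}
In the original variables, $w_\alpha=P_\alpha w$ solves
\begin{equation}\label{walpha}
\partial_tw_\alpha+(y+\bar U_0)\partial_xw_\alpha+U^y[w_\alpha]\,\partial_yP_0\bar\omega-\nu\Delta w_\alpha=-\mathcal G,
\end{equation}
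where $\mathcal G$ has the two expressions
\[
\mathcal G=P_\alpha\operatorname{curl}\operatorname{div}\big(P_{\neq}\bar U\otimes U[w]+U[w]\otimes P_{\neq}\bar U\big)
=v'P_\alpha\big(\nabla^\perp\phi\cdot\nabla w+\nabla^\perp\psi\cdot\nabla P_{\neq}f\big).
\]
By \eqref{lab} and \eqref{vel}, the first expression shows that $\mathcal G$ is $O(E/t)$ in the sense of distributions. In the second, only the modes $k\ne0$ of $\psi$ contribute. So Proposition \ref{prop:shear}(a) and \eqref{vel} give $\norm{\mathcal G}_2\lesssim E^{\an}$. Thus $\frac d{dt}\norm{w_\alpha}_2\lesssim E^{\an}$. Combining this with Lemma \ref{lem:bloch} and $\kappa>0$, we obtain
\begin{equation}\label{Eineq}
E(t)\lesssim e^{\kappa(t-s)}E(s)+\int_s^te^{\kappa(t-s')}O(s')\,ds',\qquad O(t)=t^{-1}\norm{\mathcal F(t)}_{\tilde A}.
\end{equation}

Consider the two terms of $\mathcal F$. In $\partial_z\psi^\flat\,\partial_vf$ the weight is $\tilde m_k\lesssim t$. In $\partial_v\psi^\flat\,\partial_zf$ the derivative $\partial_v$ costs a factor $t$, but the output has $k\ne0$ and $\tilde m_k\lesssim D$. So $O$ is bounded by a sum of four terms of the form
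\[
\big\lVert R^{|k|}e^{3D/2}\,\big((\xi^i\hat\psi^\flat)*\widehat{\partial f}\,\big)\big\rVert_1,\qquad i\in\{0,1\},\quad\partial\in\{\partial_z,\partial_v\}.
\]
In particular $O\lesssim\norm{w_\alpha}_2$. Gronwall's lemma gives the first condition in the definition of asymptotic linearity.

Now normalize $E_j(s_j)=1$. By \eqref{walpha} and Proposition \ref{prop:shear}(b), the functions $P_\alpha w_j(s_j+\cdot)$ are weakly equicontinuous, and each weak limit solves $\partial_tw=\mathcal Aw$. So they converge weakly to $S(\cdot)a$.

It remains to show that $\limsup O_j(s_j+s)\lesssim\norm{S(s)a}_2$ for each $s$; then \eqref{AL} follows from \eqref{Eineq} and Fatou's lemma. Since $v\to u_\infty$ in $C^1$, the functions $\hat\psi^\flat_j$ converge weakly in $L^2(-H,H)$ to a limit of norm $\lesssim\norm{S(s)a}_2$. By Proposition \ref{prop:shear}(a), $\hat f$ is bounded and Lipschitz in $\eta$, uniformly. Along any subsequence, a further subsequence of these functions therefore converges locally uniformly. The convolutions above then converge pointwise and boundedly. Their tails are uniformly small, because $f$ is bounded in the norm of radius $2$. This gives the required bound.
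\end{proof}

\subsection{Choice of the perturbation}

By Proposition \ref{prop:shear}(d) and density, there is $b$ with $\hat b\in C_c^\infty(\R)$ and $\Pi\big(e^{i\alpha x}b(u_\infty(y))\big)\ne0$. We want $w(T_1)$ to be close to $e^{i\alpha x}b(v)$.

Fix $T_1$, and consider on $[t_0,T_1]$ the norms with weight $R^{|k|}e^{\lambda D}$, $1\le\lambda\le\frac74$. In these norms the transport terms of \eqref{lin} are bounded by
\[
C_3H\big(\norm\phi_{\an}+\norm g_{\an}\big)\norm{Dw}+C(T_1)\norm w,
\]
where $C_3$ does not depend on $\Lambda$. By \eqref{E1}, the term containing $\psi$ is bounded by $C(T_1)\norm w$. By Proposition \ref{prop:global}, $H\int(\norm\phi_{\an}+\norm g_{\an})\,dt\le C\Lambda^4\theta$, with $C$ independent of $\Lambda$. So the equation \eqref{lin} propagates these norms with a total loss of radius less than $\frac18$, and with a constant $C(T_1)$ independent of $\nu$. If the viscous term is dropped from $\mathcal T$, the same is true in both directions of time. Standard energy estimates propagate $H^m$ norms in the same way.

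Let $w^0$ solve \eqref{lin} without the viscous term, backward from $w^0(T_1)=e^{i\alpha x}b(v)$. It is bounded by $C(T_1)$ in the norm of radius $\frac32$ and in $H^{N+2}$. Let $w$ solve \eqref{lin} forward from $w(t_0)=w^0(t_0)$. The difference $w-w^0$ solves \eqref{lin} with a force which is $O(\nu)$ in $L^2$ and in the norm of radius $\frac{11}8$. Therefore
\[
\norm{w(t_0)}_{\cX^N}\le C(T_1),\qquad\norm{(w-w^0)(T_1)}_2+\norm{(w-w^0)(T_1)}_{\tilde A}\le C(T_1)\nu .
\]

Choose $T_1=a_j\to\infty$ so slowly that $C(a_j)\le\nu_j^{-1/2}$ and $a_j\le t_j/2$, and call the resulting solution $w_j$. Since $\tilde m_0\lesssim t$ and $v(a_j,\cdot)\to u_\infty$, we have
\[
\norm{w_j(a_j)}_2\approx E_j(a_j)\approx\norm{\Pi P_\alpha w_j(a_j)}_2\approx1 .
\]
Lemmas \ref{lem:AL} and \ref{lem:cone} give
\[
1\lesssim E_j(t_j)\lesssim\norm{\Pi P_\alpha w_j(t_j)}_2,\qquad E_j(s)\lesssim e^{-\kappa(t_j-s)}E_j(t_j).
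\]

It remains to bound the full $L^2$ norm. By \eqref{vel}, $\frac d{dt}\norm{w_j}_2\lesssim E_j\norm{\nabla\bar\omega}_2$. By \eqref{lab} and Proposition \ref{prop:shear}(c), the last factor is $O(t)$ throughout and $O(1)$ for $t\ge t_j/2$. Hence
\[
\norm{w_j(t_j)}_2\lesssim1+\big(1+t_j^2e^{-\kappa t_j/2}\big)E_j(t_j)\lesssim E_j(t_j).
\]
Finally, the sets $\alpha+\Z$ and $-\alpha+\Z$ are disjoint and do not contain $0$, and $\Pi$ commutes with $P_\alpha$. So the real part of $w_j$ has the properties stated in Proposition \ref{prop:grow}. \qed

\appendix
\section{Proof of the cone lemma}

All norms here are those of $\cH$. By the definition of $\Pi$, there are $\kappa<\kappa_1<\kappa_2<\mu_*$ such that for $t\ge0$,
\[
\norm{S(t)(I-\Pi)}\lesssim e^{\kappa_1t},\qquad\norm{S(t)\Pi a}\gtrsim e^{\kappa_2t}\norm{\Pi a}.
\]
The second bound implies $\norm{S(s)\Pi a}\lesssim e^{-\kappa_2(t-s)}\norm{S(t)\Pi a}$ for $s\le t$. Since $\norm a\le C$, the right side of \eqref{AL} is at most $C_4\big(e^{\kappa_1t}+\norm{S(t)\Pi a}\big)$ for some $C_4$.

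Choose $M\ge3C_4$ with $E_j(a_j)\le M\norm{\Pi w_j(a_j)}$. Call a time $s\in I_j$ \emph{good} if $E_j(s)\le M\norm{\Pi w_j(s)}$. Fix $T_*$ so large that $\norm{\Pi a}\ge1/M$ and $t\ge T_*$ imply
\[
\norm{S(t)\Pi a}\ge\max\big\{e^{\kappa_1t},\,2e^{\kappa t}\norm{\Pi a}\big\}.
\]

We claim the following for large $j$. If $s$ is good, $t\in[T_*,2T_*]$ and $s+t\in I_j$, then $s+t$ is good and $\norm{\Pi w_j(s+t)}\ge e^{\kappa t}\norm{\Pi w_j(s)}$.

If not, take a sequence of counterexamples $(s_j,\sigma_j)$, and normalize $E_j(s_j)=1$. Pass to a subsequence with $\sigma_j\to t$ and $w_j(s_j)\rightharpoonup a$. Since $\Pi$ has finite rank, $\norm{\Pi a}\ge1/M$ and $\Pi w_j(s_j+\sigma_j)\to S(t)\Pi a$ in norm. Moreover,
\[
\limsup E_j(s_j+\sigma_j)\le2C_4\norm{S(t)\Pi a}.
\]
So both assertions hold for large $j$, which is a contradiction.

By iteration, $a_j$ and all times in $[a_j+T_*,b_j]$ are good. In addition,
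\[
E_j(s')\le M\norm{\Pi w_j(s')}\lesssim e^{-\kappa(b_j-s')}E_j(b_j)
\]
for every good $s'\le b_j-T_*$. Each $s\in I_j$ lies in $[s',s'+T_*]$ for some such $s'$, and then $E_j(s)\lesssim E_j(s')$. \qed

\end{document}
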